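\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title{Edge isoperimetry of sphere packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a crystallization theorem for packings of congruent balls in $\R^3$. Suppose that only $b$ balls of a finite packing touch fewer than twelve others. We show that for every $M$, all but $O(b^{3/2}/\sqrt M)$ of the centres lie on $M$ copies of the face-centred cubic lattice. This is best possible in both $b$ and $M$.

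In particular, a packing of $n$ balls with the largest number of touching pairs has all but $\eps n$ of its centres on $O(\eps^{-2})$ lattices, and a positive proportion of them on a single lattice. This is an approximate three-dimensional counterpart of the planar theorem of Heitmann and Radin. The main step is a scale-invariant rigidity estimate that allows for twin planes and for stacking faults that cross each other.
\end{abstract}

\section{Introduction}

\begin{definition}
A \emph{packing} is a set $X\subset\R^3$ in which distinct points are at distance at least $1$. Its \emph{contact graph} joins the pairs at distance exactly $1$, and has maximum degree at most $12$. A \emph{defect} is a point of degree less than $12$. The \emph{edge boundary} of a finite packing is
\[
\partial(X):=\sum_{x\in X}(12-\deg x).
\]
\end{definition}

A packing of $n$ points has $6n-\partial(X)/2$ contacts. Minimizing $\partial(X)$ is therefore the problem of Erd\H{o}s on how often the smallest distance can occur among $n$ points in space. We call the minimizers \emph{extremal}. They are also the ground states of $n$ sticky hard spheres, one of the basic models in the crystallization problem \cite{BL}.

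If the points are confined to a lattice, this is an edge isoperimetric problem in a Cayley graph of $\Z^3$, and Barber and Erde \cite{BE} solved all such problems asymptotically. The difficulty is to show that unconstrained points choose a lattice. Strachan and Swanepoel \cite{SS} met the same division for the two smallest distances in the plane: they solved the problem on the triangular lattice, and conjectured that large extremal sets always lie on it.

For the smallest distance in the plane both parts are known. Harborth \cite{Harborth} found the maximum number of contacts, and Heitmann and Radin \cite{HR} proved that all extremal sets lie on the triangular lattice. Friedrich, Kreutz and Schmidt \cite{FKS} showed that planar packings with $O(\sqrt n)$ missing contacts form polycrystals. Kreutz and Ziereis \cite{KZ} obtained polycrystals in all dimensions, for energies that favour the neighbourhoods of one reference lattice.

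Much less is known about sticky spheres in $\R^3$. The minimum of $\partial(X)$ has order $n^{2/3}$; see Bezdek \cite{Bezdek}, Bezdek and Reid \cite{BR}, and the survey \cite{BK}. Strachan \cite{Strachan} proved that extremal packings are minimally rigid and settled the cases $6\le n\le9$. Cicalese, Kreutz and Leonardi \cite{CKL} found the limit shapes when $X$ is assumed to lie in the cubic or the hexagonal close packing. Flatley and Theil \cite{FT} proved crystallization at the level of the energy per particle for a different energy, which has a three-body term.

The local structure is given by a theorem of Hales, conjectured by L.~Fejes T\'oth. A \emph{Barlow packing} is a two-way infinite stack of triangular layers, each resting in the hollows of the previous one.

\begin{theorem}[Hales \cite{Hales}]\label{the:hales}
Every nonempty packing without defects is a Barlow packing.
\end{theorem}

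By a \emph{crystal} we mean a congruent copy of the face-centred cubic lattice with minimum distance $1$. Any two consecutive layers of a Barlow packing lie in a crystal, but this crystal may be replaced by its mirror image at every layer, without any defect. These changes can be combined. For example, cut a crystal along two nonparallel layer planes, slide each side into the other set of hollows, and delete the points near the common line. A ball of radius $r$ centred on that line has only $O(r)$ defects, and is not close to any Barlow packing. Repeated reflections produce a dense set of orientations and a dense set of translations. So, unlike in the plane, the boundaries between crystals are not controlled by the defects. We show that the number of crystals is controlled nevertheless.

\begin{theorem}\label{the:main}
There is an absolute constant $C$ with the following property. If a finite packing $X$ has $b$ defects, then for every integer $M\ge1$ there are $M$ crystals that together contain all but at most
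\[
\frac{C\,b^{3/2}}{\sqrt M}
\]
points of $X$.
\end{theorem}

The bound is sharp up to the constant. Take a piece of a crystal with $N$ points and $O(N^{2/3})$ defects, and place $2M$ translates of it far apart and in general position. A crystal meets at most one translate, so $M$ crystals miss at least $MN$ points, while $b^{3/2}/\sqrt M=O(MN)$.

Since $b\le\partial(X)=O(n^{2/3})$ for an extremal packing, we obtain the following.

\begin{corollary}\label{cor:extremal}
There are absolute constants $C,c>0$ such that, for $0<\eps<1$, every extremal packing of $n$ points has all but $\eps n$ of its points on at most $C\eps^{-2}$ crystals. In particular, it has at least $cn$ points on one crystal.
\end{corollary}

Our second result is the local form of Theorem~\ref{the:main}. For a ball $B$, we write $tB$ for the concentric ball with $t$ times the radius.

\begin{theorem}\label{the:local}
There is an absolute constant $C$ with the following property. Let $X$ be a finite packing, let $B$ be a ball of radius $r\ge1$, and suppose that $CB$ contains $b$ defects. Then all but at most $Crb$ points of $X\cap B$ lie on $81$ translates of one crystal.
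\end{theorem}

\section{Proof outline of Theorems \ref{the:main} and \ref{the:local}}

Away from the defects, each point of space near $X$ belongs to a well-defined crystal. In Section~\ref{sec:twins} we show that the orientations of these crystals form trees under reflection. It follows quickly that a ball of radius $r$ with $o(r^2)$ defects has essentially two orientations, arranged in parallel slabs. This step is modelled on the two-well rigidity theorem of Dolzmann and M\"uller \cite{DM}.

Translations are harder, because thin slabs of negligible volume can shift everything behind them. We define a threshold $\eps(X)$, the defect density below which a ball containing both orientations has an essentially unique translation. Proposition~\ref{pro:threshold} states that $\eps(X)$ is bounded below independently of $X$.

Section~\ref{sec:compare} gives two ways to compare distant crystals. The first follows straight segments, and has an error that depends on $\eps(X)$. The second follows broken lines that are refracted at each change of orientation. These carry an exact $3$-adic invariant, and most of them move nearly in parallel at all scales at once. The latter estimate is in the spirit of the Lipschitz estimates of Crippa and De Lellis \cite{CD} for rough flows.

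In Section~\ref{sec:threshold} we take a ball whose defect density is comparable to $\eps(X)$. Short segments show that on horizontal planes the translation is locally a sum of three striped patterns. The broken lines carry these stripes into the other orientation, where they run in an impossible direction. So the translation is locally constant, and linear relations among nine invariants show that it is constant. These two steps use random self-correction as in \cite{BLR}. We deduce both theorems in Section~\ref{sec:proofs}.

Throughout, $X$ is a finite packing, $C$ and $c$ denote positive absolute constants that may change from line to line, and null sets are ignored. Apart from Theorem~\ref{the:hales}, whose proof is computer-assisted, we use only standard tools.

\section{Twins and laminates}\label{sec:twins}

\subsection{The twin graph}

A \emph{frame} is a crystal containing the origin. Every crystal is a coset of a unique frame. For algebraic computations we apply a similarity that takes a given frame $\Lambda$ to $\{x\in\Z^3:x_1+x_2+x_3\text{ is even}\}$. The normals of its triangular layers are then
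\[
n_0=(1,1,1),\quad n_1=(1,-1,-1),\quad n_2=(-1,1,-1),\quad n_3=(-1,-1,1).
\]
We call their directions the four \emph{axes} of $\Lambda$. Put $s_i=\frac23n_i$. The reflection $x\mapsto x-(x\cdot n_i)s_i$ takes $\Lambda$ to its \emph{twin} $\Lambda_i$, and
\begin{equation}\label{eq:twin}
\Lambda+\Lambda_i=\Lambda+\Z s_i=\Lambda_i+\Z s_i,\qquad
\Lambda\cap\Lambda_i=\{x\in\Lambda:3\mid x\cdot n_i\}.
\end{equation}
The $s_i$ sum to zero. Any three of the $n_i$ have determinant $\pm4$, so $s_1,s_2,s_3$ form a basis of $\frac13\Lambda/\Lambda$ over $\Z/3$.

The \emph{twin graph} joins each frame to its twins. Each edge has an axis, which is shared by its two ends. The first part of the next lemma is well known, and goes back to the work of \'Swierczkowski \cite{Sw} on chains of tetrahedra.

\begin{lemma}\label{lem:tree}
The twin graph is a $4$-regular forest. For every path $\Lambda^0,\dots,\Lambda^m$ in it, the group $\Lambda^0/(\Lambda^0\cap\dots\cap\Lambda^m)$ is cyclic of order $3^m$.
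\end{lemma}

\begin{proof}
Consider a walk in which consecutive edges have different axes, and let $n,n'$ be the normals of its first two edges, so that $n\cdot n'=\pm1$. Take $x\in\Lambda^0\setminus\Lambda^1$. By \eqref{eq:twin}, $3x=3y\pm2n$ with $y\in\Lambda^1$. Hence $3x\cdot n'$ is not divisible by $3$, and $3x\in\Lambda^1\setminus\Lambda^2$. By induction $3^{m-1}x\notin\Lambda^m$, so $\Lambda^m\ne\Lambda^0$ and the walk does not close. Each further intersection has index $1$ or $3$, so the order of the quotient divides $3^m$. The order of $x$ in it does not divide $3^{m-1}$.
\end{proof}

The two \emph{sides} of an edge are the two parts into which it divides its tree. The four \emph{branches} at a frame are defined likewise.

\subsection{Nine paths through an edge}\label{sec:nine}

Fix an edge $\Lambda\Lambda'$ and put $H=\Lambda+\Lambda'$. We number its axis $0$ and regard it as vertical, with upward unit vector $\nu_0$. The other axes of $\Lambda$ and $\Lambda'$ are spanned by the unit vectors
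\[
\tfrac13\nu_0+\tfrac{\sqrt8}3w_j\quad\text{and}\quad\tfrac13\nu_0-\tfrac{\sqrt8}3w_j\qquad(j=1,2,3)
\]
respectively, where $w_1,w_2,w_3$ are horizontal unit vectors with sum zero. We write $s_j'$ for the vectors of $\Lambda'$ that correspond to the $s_j$.

We choose an infinite path $\omega_j$ that leaves $\Lambda$ along axis $j$, together with unit vectors along the axes of its edges. The first vector is the one displayed above. We require that consecutive vectors have inner product $1/3$, and that all have vertical component at least $1/3$. This can be done greedily. If the last vector $\nu$ has vertical component $u\in[1/3,1]$, then the three candidates for the next are $\frac13\nu+\frac{\sqrt8}3w$, for three unit vectors $w\perp\nu$ with sum zero. One of them has vertical component at least $\frac13u+\frac{\sqrt2}3\sqrt{1-u^2}\ge\frac13$.

Choose paths $\omega_k'$ from $\Lambda'$ in the same way. Let $\gamma_{jk}$ be the two-way infinite path formed by $\omega_j$, the edge $\Lambda\Lambda'$ and $\omega_k'$. The next lemma uses the familiar description of paths in a tree by $p$-adic lattices \cite{Serre}.

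\begin{lemma}\label{lem:labels}
There are subgroups $H_{jk}$ of $\R^3$, for $j,k\in\{1,2,3\}$, such that:
\begin{enumerate}
\item[(a)] $H_{jk}$ contains every frame on $\gamma_{jk}$, and hence contains $s_0$, $s_j$ and $s_k'$;
\item[(b)] $s_i\notin H_{jk}$ for $i\ne0,j$, and $s_i'\notin H_{jk}$ for $i\ne0,k$;
\item[(c)] in each row and each column of the array $(H_{jk})$, the intersection of any two entries is contained in the third;
\item[(d)] the intersection of all entries of one row and one column is $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the integer coordinates above. All frames in the tree of $\Lambda$ lie in $Q=\Z[\frac13]\Lambda$. Let a hat denote the span in $\mathbb Q_3^3$ over the $3$-adic integers $\Z_3$. Then $\widehat\Lambda=\Z_3^3$ is self-dual, and so is the span of every other frame in the tree.

Let $\omega$ be an infinite path starting at $\Lambda$ along axis $i$, and let $W(\omega)$ be the intersection of the spans of its frames. By Lemma~\ref{lem:tree}, $W(\omega)$ is the kernel of a linear surjection $\widehat\Lambda\to\Z_3$. By \eqref{eq:twin}, its reduction modulo $3$ is $n_i^\perp$. This applies to $W(\omega_j)$, with $i=j$, and to $P_k=\widehat\Lambda\cap W(\omega_k')$, with $i=0$. So $W(\omega_j)\cap W(\omega_k')$ is generated by one vector
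\[
\xi_{jk}\equiv n_0\times n_j\pmod 3 .
\]
Put $H_{jk}=\{x\in Q:\xi_{jk}\cdot x\in\Z_3\}$. Self-duality gives (a). Since $\det(n_0,n_j,n_i)=\pm4$, we get the first half of (b), and the second half is symmetric.

Any two of $\xi_{1k},\xi_{2k},\xi_{3k}$ are independent modulo $3$, so they generate $P_k$. Symmetrically, any two of $\xi_{j1},\xi_{j2},\xi_{j3}$ generate $P_j'=\widehat{\Lambda'}\cap W(\omega_j)$. This gives (c). Finally, the surjection with kernel $W(\omega_j)$ maps $P_k$ onto $\Z_3$, and its kernel on $\widehat\Lambda\cap\widehat{\Lambda'}$ is $P_j'$. Hence $P_j'+P_k=\widehat\Lambda\cap\widehat{\Lambda'}$. The dual of this module is $\widehat H$, and $\widehat H\cap Q=H$.
\end{proof}

\subsection{The packing away from its defects}

The Delaunay cells of a Barlow packing are regular tetrahedra and octahedra, each lying between two consecutive layers.

\begin{lemma}\label{lem:barlow}
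There is an absolute constant $R\ge10$ such that, if no defect lies within distance $R/2$ of $x\in X$, then $X$ coincides with a Barlow packing on $B(x,5)$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $X_m$ with $x=0$ and $R\to\infty$. A subsequence converges locally to a packing $Y$ without defects, which is a Barlow packing by Theorem~\ref{the:hales}. For large $m$, the points of $Y$ in $B(0,20)$ correspond bijectively to nearby points of $X_m$. Contacts of $X_m$ correspond to contacts of $Y$, and the converse holds because all degrees are $12$. A tetrahedron or octahedron with distinct vertices and unit edges is regular. So each cell is moved by a rigid motion close to the identity, and these motions agree on cells with a common face. This is a contradiction.
\end{proof}

Let $Z$ be the set of points within distance $R$ of a defect. A point $p\notin Z$ is \emph{empty} if its distance from $X$ exceeds $2$. By Lemma~\ref{lem:barlow}, any other $p\notin Z$ is within distance $1$ of $X$, and lies in a Delaunay cell of $X$ whose vertices belong to a unique crystal $L(p)$. The frame of $L(p)$ is the \emph{frame of $p$}. We give the empty points a formal frame, which is an isolated vertex of the twin graph.

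Outside $Z$, the crystal $L(p)$ changes only across \emph{twin planes}. These are locally parallel, and can end only in $Z$. The crystals on the two sides of a twin plane share a layer, and their frames form an edge whose axis is normal to the plane. Also note that if $x\in X$, $p\notin Z$ and $|p-x|<1/2$, then $p$ is not empty and $x\in L(p)$.

For $A\subset\R^3$, let $\mu(A)$ be the number of defects within distance $2R$ of $A$. We often use the following fact.
\begin{equation}\label{eq:shadow}
\begin{minipage}{0.85\textwidth}
The lines of a given direction that meet $Z\cap A$ have a cross-section of area at most $C\mu(A)$.
\end{minipage}
\end{equation}

A \emph{laminate} consists of an edge $\Lambda\Lambda'$, with unit axis $\nu$, and a measurable set $S\subset\R$. It assigns to $p$ the frame $\Lambda$ if $\nu\cdot p\in S$, and $\Lambda'$ otherwise.

\begin{lemma}\label{lem:laminate}
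Let $B$ be a ball of radius $r$. Outside a set of volume $Cr\mu(2B)$, either all points of $B$ are empty, or their frames are given by a laminate.
\end{lemma}

\begin{proof}
Put $\eta=\mu(2B)/r^2$, which we may assume is small, and rescale $B$ to the unit ball. By \eqref{eq:shadow}, the pairs of points of $B$ whose segment meets $Z$ have measure at most $C\eta$. So one component of the twin graph contains the frames of all but volume $C\eta$ of $B$. Suppose that it is not the empty frame.

Consider two branches at some frame, with unit axes $\nu_1,\nu_2$. Use coordinates $y_1=\nu_1\cdot p$, $y_2=\nu_2\cdot p$, and $y_3$ along the common perpendicular. The box $[-1,1]^3$ in these coordinates lies between $B$ and $2B$. Let $A_1,A_2$ be the parts of the box with frames in the two branches. A chord of the box in direction $y_2$ or $y_3$ that misses $Z$ is contained in $A_1$ or disjoint from it.

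Let $S_1$ be the set of values of $y_1$ on the $y_3$-chords that miss $Z$ and lie in $A_1$. Then $A_1\subset\{y_1\in S_1\}$, apart from $y_3$-chords that meet $Z$. The reverse inclusion holds apart from $y_2$-chords that meet $Z$. Define $S_2$ symmetrically. Since $A_1$ and $A_2$ are disjoint, the set $\{y_1\in S_1,\ y_2\in S_2\}$ is covered by $y_1$-chords and $y_2$-chords that meet $Z$. Thus
\[
|S_1||S_2|\le C\eta(|S_1|+|S_2|),
\]
and one of $A_1,A_2$ has volume at most $C\eta$. So at every frame, at most one branch occupies more than $C\eta$ of $B$.

Only finitely many frames occur, so there is a frame $\Lambda$ in the tree at which no branch occupies more than half of $B$. Let $\Lambda'$ be its neighbour in the largest branch. At $\Lambda'$, the branch containing $\Lambda$ occupies at least a third of $B$, so the other three are small. Hence $\Lambda$ and $\Lambda'$ occupy all but $C\eta$ of $B$, and the comparison of $A_1$ with $\{y_1\in S_1\}$ gives the laminate.
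\end{proof}

From now on we fix $K=1000$ and $\delta=10^{-3}$.

\begin{definition}
A \emph{stack} is an edge $\Lambda\Lambda'$ together with a coset of $\Lambda+\Lambda'$. A point $p$ belongs to the stack if its frame is $\Lambda$ or $\Lambda'$ and $L(p)$ lies in the coset. A ball is \emph{mixed} if both sides of some edge occupy a proportion at least $\delta$ of it. It is \emph{ordered} if all but a proportion $\delta/100$ of it belongs to one stack. Put
\[
\eps(X)=\min\Bigl(1,\ \inf_B\frac{\mu(KB)}{r(B)^2}\Bigr),
\]
where $r(B)$ is the radius, and $B$ ranges over mixed balls that are not ordered.
\end{definition}

If a ball is mixed and ordered, the edge at which it is mixed must be the edge of its stack, and the stack is unique. For the same reason, two such balls have the same stack if one contains the other and has at most twice its radius.

A mixed ball with $\mu(KB)=0$ is ordered. Indeed, it has only two frames by Lemma~\ref{lem:laminate}, and adjacent crystals have common points. Mixed balls also have bounded radius, since $X$ is finite. So $\eps(X)>0$. The main part of the proof is the following uniform bound, proved in Section~\ref{sec:threshold}.

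\begin{proposition}\label{pro:threshold}
There is $c>0$ such that $\eps(X)\ge c$ for every finite packing $X$.
\end{proposition}

\section{Comparing distant crystals}\label{sec:compare}

Let $N_\rho(A)$ be the $\rho$-neighbourhood of $A$. We say that $A$ is \emph{$\eps$-clean up to scale $\rho_0$} if $\mu(N_\rho(A))\le\eps\rho^2$ for all $0<\rho\le\rho_0$. Letting $\rho\to0$, we see that no defect then lies within distance $2R$ of $A$.

\subsection{Segments}

\begin{lemma}\label{lem:segment}
There is $c_1>0$ such that the following holds. Let $\ell$ be a segment from $p$ to $q$ that is perpendicular to two axes of $\Lambda$, and let $i,j$ be the other two axes. Suppose that $\ell$ is $c_1\eps(X)$-clean up to scale $4K|p-q|$. Suppose also that at least half of every initial and every terminal part of $\ell$ has frame $\Lambda$. Then $L(p)$ and $L(q)$ lie in the same coset of $\Lambda+\Z s_i+\Z s_j$.
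\end{lemma}

\begin{proof}
Parametrize $\ell$ by arc length. It cannot cross a twin plane parallel to itself, so each frame on it is $\Lambda$ or lies in branch $i$ or $j$.

We first give a criterion for a ball to be mixed. Suppose that, within distance $\sigma$ of $\ell(u)$, the parts of $\ell$ with frame $\Lambda$ and with other frames both have length at least $\sigma/2$. Then one branch, say $i$, has length at least $\sigma/4$. Consider the points $\ell(t)+y$, where $|t-u|\le\sigma$, $|y|\le\sigma$, and $y$ is perpendicular to axis $i$. Such a point is on the same side of the edge $\Lambda\Lambda_i$ as $\ell(t)$, unless the segment between them meets $Z$.

A defect at distance $d>2R$ from $\ell$ can cause this only if $d\le2\sigma$, only for $t$ in an interval of length $C$, and only for $y$ in a sector of angle $C/d$. Cleanness gives $\sum_{d\le2\sigma}1/d\le Cc_1\sigma$. So both sides of the edge have volume at least
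\[
\tfrac\pi4\sqrt{2/3}\,\sigma^3-Cc_1\sigma^3\ge\tfrac12\sigma^3
\]
in $B(\ell(u),4\sigma)$, if $c_1$ is small. This ball is therefore mixed. It is also ordered if $c_1<K^{-2}$, by the definition of $\eps(X)$.

Let $f$ be a continuous function with slope $1$ where the frame is $\Lambda$, and slope $-1$ elsewhere. Call $[t_1,t_2]$ \emph{rising} if $f(t_1)\le f\le f(t_2)$ on it. The whole segment is rising. We show that the first and last crystals of a rising interval lie in the same coset of $\Lambda+\Z s_i+\Z s_j$, by induction on the number of twin planes crossed in its interior.

If $f$ is increasing, the crystal is constant. Otherwise choose $u<v$ to maximize $f(u)-f(v)$. Then $t_1<u<v<t_2$, the maximum of $f$ on $[t_1,v]$ is at $u$, and its minimum on $[u,t_2]$ is at $v$. So $[t_1,u]$ and $[v,t_2]$ are rising, and the inductive hypothesis applies to them.

Let $\sigma\le v-u$. Since $f(u+\sigma)\le f(u)$, other frames fill at least half of $[u,u+\sigma]$. If $u-\sigma\ge t_1$, then $\Lambda$ fills at least half of $[u-\sigma,u]$. If not, it fills at least half of $[t_1,u+\sigma]$. By the criterion, all balls about $\ell(u)$ of radius at most $4(v-u)$ are mixed and ordered, so they have the same stack. The same holds at $\ell(v)$, and the two stacks agree since $B(\ell(v),2(v-u))\subset B(\ell(u),4(v-u))$. Looking at very small balls, we see that this stack has edge $\Lambda\Lambda_i$ or $\Lambda\Lambda_j$, and contains the crystals just before $u$ and just after $v$. By \eqref{eq:twin}, this completes the induction.
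\end{proof}

\begin{definition}\label{def:standard}
A ball $B$ of radius $r\ge10R$ is \emph{laminated} if the second case of Lemma~\ref{lem:laminate} holds for $500B$. For such a ball we put $\eta=\mu(KB)/r^2$. We use coordinates $p=(x,z)\in\R^2\times\R$ in which $B$ is the unit ball and the axis of the laminate is vertical. Thus there is a set $E$ of volume at most $C\eta$ such that each point of $500B\setminus E$ has frame $\Lambda$ if $z\in S$, and $\Lambda'$ otherwise.

We use the notation of Section~\ref{sec:nine} for this edge. Put $t_k(x)=w_k\cdot x$, and let $a_k$ be a horizontal unit vector perpendicular to $w_k$. Fix a point in each crystal, and let $\tau(p)$ be the one in $L(p)$.
\end{definition}

Let $\{j,k,l\}=\{1,2,3\}$. The vector $a_k$ is perpendicular to the axes $0$ and $k$ of both frames. We call the step from $p$ to $q=p+ha_k$ \emph{regular} if $p,q\notin E$ and
\[
\tau(q)-\tau(p)\in
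\begin{cases}
\Lambda+\Z s_j+\Z s_l&\text{if }z\in S,\\
\Lambda'+\Z s_j'+\Z s_l'&\text{otherwise.}
\end{cases}
\]

\begin{lemma}\label{lem:steps}
Let $B$ be laminated and let $R/r\le\lambda\le1/10$. Choose $p\in50B$ and $h\in[-\lambda,\lambda]$ uniformly. The step from $p$ to $p+ha_k$ fails to be regular with probability at most $C(\eta+\lambda\eta/\eps(X))$.
\end{lemma}

\begin{proof}
We check the hypotheses of Lemma~\ref{lem:segment}. The laminate is constant on the segment. Apply the Hardy--Littlewood maximal inequality to $E$ along lines of direction $a_k$. It shows that the hypothesis on frames fails with probability at most $C\eta$.

For cleanness, return to the original scale and cut space into slabs of thickness $\lambda r$ perpendicular to $a_k$. For each slab, take the defects counted by $\mu(KB)$ that lie within distance $5K\lambda r$ of it, and project them along $a_k$. If the segment from a point $p$ of the slab is not clean, then the maximal function of the projected counting measure exceeds $c\eps(X)$ at the projection of $p$. Each defect is used for boundedly many slabs. By the maximal inequality in the plane, these points $p$ have total volume at most $C\lambda r\mu(KB)/\eps(X)$.
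\end{proof}

\subsection{Strands}

For a laminated ball, put
\[
A(z)=\frac1{\sqrt2}\int_0^z1_S,\qquad A'(z)=\frac z{\sqrt2}-A(z),\qquad g_{jk}(z)=A(z)w_j-A'(z)w_k .
\]
The constants in the next lemma do not depend on $\eps(X)$.

\begin{lemma}\label{lem:strands}
Let $B$ be laminated, let $j,k\in\{1,2,3\}$, and let $\beta>0$ be sufficiently small. From the triples $(x,z,z')$ with $|x|\le30$ and $|z|,|z'|\le1$, one can remove a set of measure at most $C_\beta\eta$ so that the following holds. For fixed $z,z'$, there is an area-preserving map $\varphi$ on the remaining points $x$ such that:
\begin{enumerate}
\item[(a)] $(x,z),(\varphi(x),z')\notin E$ and $\tau(x,z)\equiv\tau(\varphi(x),z')\pmod{H_{jk}}$;
\item[(b)] $|\varphi(x)-x-g_{jk}(z')+g_{jk}(z)|\le\beta$;
\item[(c)] $|\varphi(x)-\varphi(y)-(x-y)|\le C\beta|x-y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a frame $F$ on $\gamma=\gamma_{jk}$, let $\nu,\nu'$ be the unit vectors of its two edges on $\gamma$, and put $v_F=\nu+\nu'$. Then $v_F\cdot\nu=v_F\cdot\nu'=4/3$, and $v_F$ is perpendicular to the other two axes of $F$. Its vertical component is at least $2/3$.

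Consider the vector field that equals $v_F$ at points with frame $F\in\gamma$, and vanishes at all other points outside $Z$. Its normal component is continuous across every twin plane, so it is divergence-free outside $Z$. We call its nonconstant trajectories \emph{strands}. A strand is a broken line, parametrized by height, with horizontal speed less than $5/2$. It continues until it meets $Z$. Its frames stay on $\gamma$, so $\tau$ is constant modulo $H_{jk}$ along it by Lemma~\ref{lem:labels}(a).

We define $\varphi$ by following strands from height $z$ to height $z'$. Since flux is conserved, following strands changes horizontal areas by a bounded factor. It preserves them when both ends have frame $\Lambda$ or $\Lambda'$.

In the two claims below we work at the original scale, with strands that start at height $z$ in the given disc, outside $E$, and run towards height $z'$. \emph{Clean} means $\beta^4$-clean up to scale $300r$.

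\begin{claim}\label{cla:parallel}
Let $\psi,\psi'$ be clean arcs of strands over the same interval of heights, and put $d=\psi'-\psi$. Then $\max|d|\le C\min|d|$. Suppose moreover that $E$ has density at most $\beta^4$ in all balls of radius at most $150r$ about the two ends of $\psi$. Then the values of $d$ at the two ends differ by at most $C\beta\min|d|$.
\end{claim}

\begin{proof}
We define linear maps $U_F\colon\R^3\to\R^2$ for $F\in\gamma$. The kernel of $U_F$ is spanned by $v_F$. The maps $U_\Lambda$ and $U_{\Lambda'}$ are the identity on the horizontal plane. The maps at the two ends of an edge with vector $\nu$ agree on $\nu^\perp$. These conditions determine all $U_F$.

Projection along $\nu+\nu'$ is an isometry from $\nu^\perp$ to $\nu'^\perp$, because it is the restriction of a reflection. So each $U_F$ is an isometry on these planes, and the $U_F$ are uniformly bounded. The pullback of the area form by $U_F$ is the flux form of $\frac34v_F$. Hence $U_F$ has determinant at least $1/2$ on the horizontal plane.

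To any other frame in the same tree, assign the map of the nearest frame on $\gamma$. To all remaining frames, including the empty one, assign $U_\Lambda$. The maps at the two ends of any edge differ by a map of rank at most one, so all their convex combinations have horizontal determinant at least $1/2$.

Together these maps define a bounded $\R^2$-valued $1$-form that is closed outside $Z$ and vanishes along strands. Multiply it by a $1$-Lipschitz cutoff that is $0$ on $Z$ and $1$ at distance $2R$ from the defects, and call the result $U$. Let $U_\sigma$ be its convolution with a standard mollifier of radius $\sigma$. Then
\[
|\mathrm dU_\sigma(p)|\le C\sigma^{-3}\mu(B(p,\sigma)).
\]

Let $\rho=\max|d|\le70r$. The convolution of $U$ with the mollifiers of radii $\sigma$ and $2\sigma$ is an average of translates of $U_\sigma$, and also of $U_{2\sigma}$. Apply Stokes' theorem between $\psi$ and its translates. For $\sigma\le\beta\rho$ we get
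\[
\Bigl|\int_\psi(U_{2\sigma}-U_\sigma)\Bigr|\le C\sigma+\frac{C\mu(N_{4\sigma}(\psi))}\sigma\le C\sigma .
\]
Here and below, the defect counts vanish when $\sigma<R$, by cleanness and since $\beta$ is small. As $\int_\psi U=0$, summing over dyadic scales gives $|\int_\psi U_\sigma|\le C\sigma$. The same holds for $\psi'$.

Now take $\sigma=\beta\rho$, and let $\Delta(t)$ be the integral of $U_\sigma$ along the horizontal segment from $\psi(t)$ to $\psi'(t)$. These segments sweep out a surface that has area at most $C\sigma^2$ in any ball of radius $3\sigma$. By Stokes' theorem, any two values of $\Delta$ differ by at most
\[
C\sigma+C\mu(N_{2\rho}(\psi))/\sigma\le C\beta\rho .
\]
Apply Lemma~\ref{lem:laminate} to $B(\psi(t),2\rho)$. The exceptional set, together with the set where the cutoff is not $1$, has volume at most $C\beta^4\rho^3=C\beta\sigma^3$. Therefore
\[
\Delta(t)=T(t)d(t)+O(\beta\rho),
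\]
where $T(t)$ is one of the convex combinations above. On the horizontal plane, $T(t)$ and its inverse are bounded. So $|\Delta|\ge c\rho$ where $|d|=\rho$, and it follows that $|d|\ge c\rho$ at all heights. Under the extra hypothesis, we may take $T$ to be the identity at both ends. This gives the second statement.
\end{proof}

\begin{claim}\label{cla:clean}
The starting points of the strands that do not have a clean arc from height $z$ to height $z'$ have area at most $C\beta^{-4}\mu(KB)$.
\end{claim}

\begin{proof}
A clean arc stays away from $Z$ and can be continued. So for each such strand we can stop just before cleanness first fails. We obtain an initial arc $\psi$, which is clean or is a single point, and a radius $\rho\le300r$ with $\mu(N_{2\rho}(\psi))>\beta^4\rho^2$. As $\beta^4R^2<1$, we may take $\rho\ge R$.

Suppose that one defect is counted for two such arcs, with radii $\rho'\le\rho$. Then the arcs are within distance $C\rho$ at some common height. By Claim~\ref{cla:parallel}, their starting points are within distance $C_1\rho$, for an absolute constant $C_1$. Apply the Vitali covering lemma to the closed discs of radius $C_1\rho$ about the starting points. Disjoint discs use disjoint sets of defects, so $\sum\beta^4\rho^2\le\mu(KB)$ over the selected discs.
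\end{proof}

Return to the coordinates of Definition~\ref{def:standard}, and remove the triples in Claim~\ref{cla:clean}. Also remove those with an end in $E$, or with an end at which the maximal function of $E$ exceeds $\beta^4$. These have measure at most $C_\beta\eta$. Now (a) holds, and (c) follows from Claim~\ref{cla:parallel}.

Outside $E$, the horizontal velocity of a strand is the derivative of $g_{jk}$. The average length of a strand inside $E$ is at most $C\eta$. By Markov's inequality, (b) holds after removing a further measure $C\eta/\beta$.
\end{proof}

\section{Existence of a uniform threshold}\label{sec:threshold}

\subsection{A lemma on stripes}

The next lemma says that a map close to a translation cannot turn stripes in one direction into stripes in the other two, however fine they are.

\begin{lemma}\label{lem:stripes}
Let $\alpha>0$ be sufficiently small. Let $D$ be the unit disc, let $F\subset D$ satisfy $|D\setminus F|\le\alpha^4$, and let $f_1,f_2,f_3\colon\R\to\Z/3$ be measurable. Suppose that for each permutation $(j,k,l)$ of $(1,2,3)$ we have
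\[
f_k(t_k(x))-f_l(t_l(x))=G(t_j(\varphi(x)))+G'(t_l(\varphi(x)))\qquad(x\in F).
\]
Here $G,G'$ are measurable functions into an abelian group containing $\Z/3$, and $\varphi\colon F\to\R^2$ satisfies $|\varphi(x)-\varphi(y)-(x-y)|\le\alpha|x-y|$. All three may depend on the permutation. Then each $f_k\circ t_k$ is constant on $\frac1{10}D$ outside a set of area $C\alpha$.
\end{lemma}

\begin{proof}
By the maximal inequality, we can choose $x_0\in F\cap\frac1{10}D$ so that $D\setminus F$ has density at most $\alpha^2$ in every disc about $x_0$. We may also assume that each $t_k(x_0)$ is a density point of the level set of $f_k$ containing it. After translating and subtracting constants, $x_0=0$, $\varphi(0)=0$ and $f_k(0)=0$. The function
\[
m(\rho)=\max_k\frac{|\{t\in[-\rho,\rho]:f_k(t)\ne0\}|}\rho
\]
is continuous and tends to $0$ with $\rho$. If $m(1/2)\le2\alpha$ we are done. Otherwise $m(\rho)=2\alpha$ for some $\rho<1/2$, and we rescale so that $\rho=1$. Replacing $x$ by $-x$ if necessary, some $f_k$ is nonzero on a set $T\subset[0,1]$ of measure at least $\alpha$.

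Use $(t_j,t_l)$ as coordinates, and put $Y(u,v)=G(u)+G'(v)$. Let $P$ be the hexagon $\{|t_1|,|t_2|,|t_3|\le1\}$. Then $Y\circ\varphi$ is defined and zero on all but area $C\alpha$ of $P$. The map $\varphi$ moves these points by at most $C\alpha$, and changes areas by a factor $1+O(\alpha)$. So $Y=0$ on all but area $C\alpha$ of $P$.

Choose $x$ at random, with $t_k(x)$ uniform in $T$ and $t_j(x)$ independent and uniform in $[-0.6,-0.4]$. Then $|t_l(x)|\le0.6$. With probability $1-O(\alpha)$ we have $x\in F$ and $f_l(t_l(x))=0$, and therefore $Y(\varphi(x))\ne0$.

On the other hand, write $\varphi(x)=(u,v)$ when $x\in F$. Then $|u|,|v|\le0.7$. On each line where $t_k$ is constant, $u$ and $v$ are bi-Lipschitz functions of $t_j(x)$, so each has a bounded density. Choose $u',v'$ independently and uniformly in $[-0.1,0.1]$. The points $(u,v')$, $(u',v)$ and $(u',v')$ lie in $P$ and have bounded densities. So with probability $1-O(\alpha)$,
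\[
Y(u,v)=Y(u,v')+Y(u',v)-Y(u',v')=0 .
\]
This is a contradiction for small $\alpha$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:threshold}}

Suppose that $\eps(X_m)\to0$ for some sequence of packings. Choose mixed balls $B=B_m$ that are not ordered, with
\begin{equation}\label{eq:choice}
\eta=\mu(KB)/r^2\le2\eps(X_m).
\end{equation}
Since $\mu(KB)\ge1$, we have $r\to\infty$. For large $m$ the ball is laminated, and both $S$ and its complement have measure at least $c$ in $[-1,1]$. We show that $B$ is ordered for large $m$, which is a contradiction.

All heights below lie in $[-1,1]$. A random vector is \emph{spread} if it has a density bounded independently of $m$. An event holds \emph{with high probability} if its probability tends to $1$ as $m\to\infty$.

\begin{claim}\label{cla:constant}
Let $(x,z)$ and $(y,z)$ be spread random points of the same height, with $|x|\le25$ and $|x-y|\le\zeta$. Then
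\[
\limsup_{m\to\infty}\ \Pr\bigl(\tau(x,z)\not\equiv\tau(y,z)\bmod H\bigr)
\]
tends to $0$ with $\zeta$, uniformly for a given bound on the two densities.
\end{claim}

\begin{proof}
Fix a small $\alpha$, and then a much smaller $\lambda$. Choose $x_0$ uniformly with $|x_0|\le26$, and choose $z\in S$ and $z'\notin S$ uniformly. By \eqref{eq:choice} and Lemma~\ref{lem:steps}, a proportion at most $C\lambda+o(1)$ of the steps of length at most $10\lambda$ are irregular. So, with probability $1-O(\sqrt\lambda)-o(1)$, this proportion is at most $\sqrt\lambda$ among the steps that start in the horizontal disc of radius $10\lambda$ about $(x_0,z)$. The same holds about the nine points $(x_0+g_{jk}(z')-g_{jk}(z),z')$.

Regular steps at height $z$ preserve the coset of $\frac13\Lambda$. Those in direction $a_k$ also preserve the coefficient of $s_k$ in $\frac13\Lambda/\Lambda$. Hence, outside a proportion $C\sqrt\lambda$ of the disc of radius $2\lambda$ about $x_0$,
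\[
\tau(x,z)\equiv\tau_0+\sum_{i=1}^3f_i(t_i(x))s_i\pmod\Lambda
\]
for some $\tau_0$ and some $f_i\colon\R\to\Z/3$. About each of the nine points at height $z'$ there is a similar formula, with $\tau_0'$, $f_i'$ and $s_i'$.

Let $(j,k,l)$ be a permutation, and apply Lemma~\ref{lem:strands} to $\gamma_{jk}$ with $\beta=\lambda$. With high probability, $\varphi$ is defined on all but a proportion $o(1)$ of the disc $|x-x_0|\le\lambda$, and maps it into the corresponding disc of radius $2\lambda$. Modulo $H_{jk}$ we have $s_0\equiv s_j\equiv s_k'\equiv0$ and $s_l\equiv-s_k$. So Lemma~\ref{lem:strands}(a) reads
\[
\bigl(f_k(t_k(x))-f_l(t_l(x))\bigr)s_k\equiv\tau_0'-\tau_0+f_j'(t_j(\varphi(x)))s_j'+f_l'(t_l(\varphi(x)))s_l',
\]
outside a proportion $C\sqrt\lambda+o(1)$. By Lemma~\ref{lem:labels}(b), $s_k$ has order $3$ modulo $H_{jk}$. Thus Lemma~\ref{lem:stripes} applies. It shows that $\tau(\cdot,z)$ is constant modulo $\Lambda$ on all but a proportion $C\alpha$ of the disc of radius $\lambda/10$ about $x_0$. The same argument applies to heights $z\notin S$, with the two frames interchanged.

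Now let $x,y,z$ be as in the claim, with $\zeta\le\lambda/20$, and choose $x_0$ uniformly within distance $\lambda/20$ of $x$. Both $\tau(x,z)$ and $\tau(y,z)$ agree modulo $H$ with the most common value on the disc of radius $\lambda/10$ about $x_0$, except with probability $O(\alpha+\sqrt\lambda)+o(1)$. The implied constant depends only on the density bound.
\end{proof}

Suppose that $(x,z,z')$ is spread and $|x|\le20$. Combining Lemma~\ref{lem:strands}(a) and (b) with Claim~\ref{cla:constant}, and letting $\beta\to0$, we find that with high probability
\begin{equation}\label{eq:transport}
\tau(x+g_{jk}(z),z)\equiv\tau(x+g_{jk}(z'),z')\pmod{H_{jk}}.
\end{equation}

\begin{claim}\label{cla:second}
There is $c_2>0$ such that the following holds. Let $\{j,k,l\}=\{1,2,3\}$, and choose $z$, $|x|\le10$ and $|h|,|h'|\le c_2$ independently and uniformly. For $u,v\in\{0,1\}$ put
\[
q_{uv}=\bigl(x+uh(w_k-w_j)+vh'(w_l-w_j),\ z\bigr).
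\]
Then $\sum_{u,v}(-1)^{u+v}\tau(q_{uv})\in H$ with high probability.
\end{claim}

\begin{proof}
The ranges of $A$ and $A'$ on $[-1,1]$ are intervals of length at least $c$. For small $c_2$, we can therefore choose $A_0$ independently and uniformly in an interval of length $c_2$, so that there are heights $z_{uv}\in S$ with $A(z_{uv})=A_0+uh+vh'$. Any two of the five heights $z,z_{uv}$ form a spread pair.

Fix $i\in\{1,2,3\}$. Let $p_{uv}$ be obtained by moving $q_{uv}$ to height $z_{uv}$, with horizontal displacement $g_{ji}(z_{uv})-g_{ji}(z)$. Then
\[
p_{uv}=\bigl(y+uhw_k+vh'w_l-A'(z_{uv})w_i,\ z_{uv}\bigr),\qquad y=x+A_0w_j-g_{ji}(z).
\]
So $p_{0v}$ and $p_{1v}$ are related as in \eqref{eq:transport} by $g_{ki}$, and $p_{u0}$ and $p_{u1}$ are related by $g_{li}$. With high probability, the alternating sum of the $\tau(p_{uv})$ lies in $H_{ki}\cap H_{li}$, which is contained in $H_{ji}$ by Lemma~\ref{lem:labels}(c). Also $\tau(p_{uv})\equiv\tau(q_{uv})$ modulo $H_{ji}$.

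Hence the sum in the claim lies in $H_{ji}$ for all $i$. Interchanging the two frames, it also lies in $H_{ij}$ for all $i$. By Lemma~\ref{lem:labels}(d) it lies in $H$.
\end{proof}

The vectors $w_k-w_j$ and $w_l-w_j$ are parallel to $a_l$ and $a_k$. Fix $l$, and consider
\[
D(x,h)=\tau(x+ha_l,z)-\tau(x,z)\bmod H .
\]
By Claim~\ref{cla:second}, for $|h|\le c_2$ this is unchanged, with high probability, by a short random move of $x$ in either of the directions $a_k$ with $k\ne l$. A bounded number of such moves joins any two points of the disc of radius $3$. So $D(x,h)=D(x',h)$ with high probability whenever $(x,x',h,z)$ is spread, $|x|,|x'|\le3$ and $|h|\le c_2$.

Now let $(x,h,z)$ be spread, with $x$ and $x+ha_l$ in the disc of radius $2$, and let $x'$ be independent and uniform in the unit disc. For each large fixed $N$, with high probability
\[
D(x,h)=\sum_{i=0}^{N-1}D\bigl(x+\tfrac{ih}Na_l,\tfrac hN\bigr)=N\cdot D\bigl(x',\tfrac hN\bigr).
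\]
By Claim~\ref{cla:constant}, the limiting probability that the right side is nonzero tends to $0$ as $N\to\infty$. Therefore $D(x,h)=0$ with high probability.

Using two directions $a_l$, we see that two random points of the same horizontal unit disc have congruent $\tau$ modulo $H$ with high probability. Apply \eqref{eq:transport} with $|x|\le1/4$, noting that $|g_{jk}|\le1/\sqrt2$. It follows that two independent random points of $B$ have, with high probability, congruent $\tau$ modulo every $H_{jk}$, and hence modulo $H$. So $B$ is ordered for large $m$. This proves Proposition~\ref{pro:threshold}. \qed

\section{Proofs of Theorems \ref{the:main} and \ref{the:local}}\label{sec:proofs}

\subsection{The rigidity estimate}

\begin{proposition}\label{pro:rigid}
Let $B$ be a ball of radius $r\ge10R$. Outside a set of volume $Cr\mu(KB)$, one of the following holds on $B$. Either all points are empty, or there is an edge $\Lambda\Lambda'$ such that all frames are $\Lambda$ or $\Lambda'$ and all crystals $L(p)$ lie in one coset of $\frac13(\Lambda+\Lambda')$.
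\end{proposition}

\begin{proof}
By Lemma~\ref{lem:laminate} we may assume that $B$ is laminated. Regular steps preserve $\tau$ modulo $\frac13H$. Apply Lemma~\ref{lem:steps} with $\lambda=1/10$. By Proposition~\ref{pro:threshold}, its error is $O(\eta)$. Two random points of a horizontal disc of radius $10$ are joined by a bounded number of steps. So there is a function $\bar\tau$ with $\tau(x,z)\equiv\bar\tau(z)$ modulo $\frac13H$ for $|x|\le10$ and $|z|\le1$, outside a set of volume $C\eta$.

Now apply Lemma~\ref{lem:strands} with a fixed $\beta$ and with $|x|\le1$. For all pairs $z,z'$ outside a set of measure $C\eta$, we get
\[
\bar\tau(z)-\bar\tau(z')\in\tfrac13H+H_{jk}\qquad\text{for all }j,k.
\]
Since $H\subset H_{jk}$, three times this difference lies in every $H_{jk}$, and hence in $H$. So $\bar\tau$ is constant modulo $\frac13H$ outside a set of measure $C\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:local}]
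Apply Proposition~\ref{pro:rigid} to the concentric ball of radius $\max(2r,10R)$. Let $x\in X\cap B$. If the first case holds, or if $x$ is not in the coset, then the open ball $B(x,1/2)$ lies in the exceptional set. These balls are disjoint, which bounds the number of such $x$. The coset is a union of $3\cdot27=81$ translates of $\Lambda$.
\end{proof}

\subsection{Counting the crystals}

Fix $r\ge10R$. If $p$ has frame $\Lambda$, its \emph{type} is the pair $(\Lambda,\,L(p)+\frac19\Lambda)$. For twins we have $\frac13(\Lambda+\Lambda')\subset\frac19\Lambda$. So in the second case of Proposition~\ref{pro:rigid} the nonexceptional points have at most two types, one for each frame. The coset of either type contains all their crystals.

For a type $\kappa$, let $v_\kappa(p)$ be the proportion of $B(p,r)$ that has type $\kappa$. This is a continuous function of compact support. Call $\kappa$ \emph{large} if $v_\kappa\ge2/5$ somewhere.

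\begin{lemma}\label{lem:types}
If $X$ has $b$ defects, then there are at most $Cb/r^2$ large types.
\end{lemma}

\begin{proof}
Let $\Omega_\kappa$ be the union of the balls $B(p,Kr)$ with $v_\kappa(p)\ge1/5$. If a defect is counted by $\mu(\Omega_\kappa)$, then $\kappa$ occupies volume $cr^3$ within distance $Cr$ of it. So each defect is counted for at most $C$ types. It suffices to prove that $\theta:=\mu(\Omega_\kappa)/r^2$ is bounded below for large types $\kappa$.

Suppose that $\theta$ is small, and choose $p_0$ with $v_\kappa(p_0)=2/5$. By Proposition~\ref{pro:rigid}, the frame of $\kappa$ and one of its twins occupy proportions $2/5+O(\theta)$ and $3/5+O(\theta)$ of $B(p_0,r)$. Let $e$ be their edge. Move the centre along a line perpendicular to the axis of $e$, up to the first point $p_1$ with $v_\kappa(p_1)=1/5$. The moving ball stays in $\Omega_\kappa$.

By \eqref{eq:shadow}, all but a proportion $O(\theta)$ of its points avoid $Z$ during the motion, and these stay on their side of $e$. So the two sides of $e$ occupy $2/5+O(\theta)$ and $3/5+O(\theta)$ of $B(p_1,r)$. By Proposition~\ref{pro:rigid}, two types fill all but $O(\theta)$ of this ball, so they must have these two proportions. This contradicts $v_\kappa(p_1)=1/5$.
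\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Consider the balls $B$ of radius $r\ge10R$ centred on the grid $\frac r2\Z^3$. The balls $\frac12B$ cover space, and $\sum_B\mu(KB)\le Cb$. Apply Proposition~\ref{pro:rigid} to each $B$.

If the first case holds, or if the exceptional set fills more than a fifth of $B$, then $\frac12B$ contains at most $Cr\mu(KB)$ points of $X$. Otherwise one of the two types is large. As in the proof of Theorem~\ref{the:local}, its coset contains all but $Cr\mu(KB)$ points of $X\cap\frac12B$. Each such coset is a union of $729$ crystals. By Lemma~\ref{lem:types}, there is an absolute constant $C_2\ge1$ such that at most $C_2b/r^2$ crystals contain all but $C_2rb$ points of $X$.

If $M\le C_2b/(10R)^2$, take $r=\sqrt{C_2b/M}$. For larger $M$ take $r=10R$, which leaves at most $10RC_2b$ points uncovered. This is $O(b^{3/2}/\sqrt M)$ as long as $M\le20RC_2b$. If $M>20RC_2b$, we can cover each remaining point by a crystal of its own.
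\end{proof}

\section{Conclusion}

Theorem~\ref{the:main} shows that packings with $O(n^{2/3})$ defects lie, up to a small proportion of their points, on boundedly many lattices. The proof uses only the number of defects, and in that generality the bound is sharp. We have not tried to make the constants explicit.

For extremal packings more should be true. We expect that all but $o(n)$ of their points lie in a single Barlow packing, but we have not proved this, nor have we determined the asymptotics of the minimum of $\partial(X)$. Both questions seem to need sharp lower bounds for the number of contacts lost along a free surface and along a boundary between two crystals. It would also be interesting to find the smallest number that can replace $81$ in Theorem~\ref{the:local}.

\end{document}
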